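# Einstein metrics and Seiberg–Witten theory: from one third to one quarter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Einstein 4-manifold with a non-zero Seiberg–Witten invariant and $c_1^+\ne0$ satisfies $2\chi+3\tau>\frac34(c_1^+)^2$. Consequently, a minimal surface of general type $X$ blown up at $k\ge\frac14c_1^2(X)$ points carries no Einstein metric. The previous constants, due to LeBrun, were $\frac23$ and $\frac13$. The underlying curvature estimate holds for all metrics with constant scalar curvature and $\delta W_+=0$, and in this class the constant $\frac34$ is optimal.

## 1. Introduction

All manifolds are smooth, closed, connected and oriented. For a Riemannian 4-manifold $(M,g)$ with scalar curvature $s$ and self-dual Weyl curvature $W_+$, put
$$\mathcal E(g)=\frac1{4\pi^2}\int_M\Big(\frac{s^2}{24}+2|W_+|^2\Big).$$
If $g$ is Einstein, then $\mathcal E(g)=(2\chi+3\tau)(M)$. Lower bounds for $\mathcal E$ therefore obstruct Einstein metrics.

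### Previous results

Consider a spin$^c$ structure with non-zero Seiberg–Witten invariant, and let $c_1^+$ be the self-dual part of its first Chern class. LeBrun [L3] proved that every metric satisfies
$$\int_M\Big(\tfrac23s-2\sqrt{\tfrac23}\,|W_+|\Big)^2\ge32\pi^2(c_1^+)^2,\qquad\text{and hence}\qquad \mathcal E(g)\ge\tfrac23(c_1^+)^2. \tag{1}$$
He deduced that, for a minimal surface of general type $X$, the manifold $X\#k\overline{\mathbb{CP}}_2$ has no Einstein metric when $k\ge\frac13c_1^2(X)$. This improved his earlier thresholds $\frac23$ [L1] and $\frac{25}{57}$ [L2]. Ishida and LeBrun [IL] extended the obstruction, with the same constant, to other connected sums.

To my knowledge $\frac13$ has not been improved since, and it is the threshold used in the September 2026 survey [L6]. The threshold $\frac14$ was obtained in [L3, §3] only for Einstein metrics with $W_+\equiv0$.

### New results

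Call a spin$^c$ structure *admissible for $g$* if $c_1^+\neq0$ and the perturbed Seiberg–Witten equations (4) below are solvable for every smooth perturbation $\eta$ with $\int\eta\wedge c_1^+\ge0$. When $c_1^+\ne0$, a non-zero Seiberg–Witten invariant implies admissibility (see §2). If $b_+=1$, the invariant is taken in the chamber of $g$.

**Theorem A.** *Let $(M^4,g)$ have constant scalar curvature and $\delta W_+=0$. For every admissible spin$^c$ structure,*
$$\mathcal E(g)\ge\tfrac34(c_1^+)^2. \tag{2}$$
*If equality holds, then $g$ is almost-Kähler, $W_+\equiv0$, and $5\chi+6\tau=0$. If $g$ is Einstein, the inequality is strict:*
$$(2\chi+3\tau)(M)>\tfrac34(c_1^+)^2 .$$

**Theorem B.** *Let $X$ be a 4-manifold with $(2\chi+3\tau)(X)>0$ and a non-zero Seiberg–Witten invariant (for small perturbations, if $b_+=1$). Then $X\#k\overline{\mathbb{CP}}_2\#\ell(S^1\times S^3)$ has no Einstein metric if*
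$$k+4\ell\ge\tfrac14(2\chi+3\tau)(X).$$
*In particular, a minimal surface of general type $X$ blown up at $k\ge\frac14c_1^2(X)$ points has no Einstein metric.*

**Theorem C.** *Under the hypotheses of (2), the constant $\frac34$ cannot be increased.*

Section 6 also improves the Ishida–LeBrun obstruction and gives examples. Unlike (1), inequality (2) uses differential equations satisfied by the metric. I do not claim that $\frac14$ is optimal in Theorem B.

### Method

We combine the harmonic form $2\pi c_1^+$ and the tensor $W_+$ into one Hermitian endomorphism $H$ of $\Lambda^+\otimes\mathbb C$. The equation $\delta W_+=0$ gives an integral identity for harmonic spinors whose gradient term is at most $\lambda_{\max}(H)|\nabla\Phi|^2$. A large perturbation of the Seiberg–Witten equations, adapted to $H$, then eliminates the spinor. Since $\lambda_{\max}$ is convex, its Laplacian is bounded below by an algebraic expression. This reduces (2) to two elementary inequalities.

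Large perturbations go back to Taubes [T] and were used for curvature estimates in [L4]. Curvature-dependent perturbations appear in [FM]. The idea of playing $\delta W_+=0$ against a harmonic 2-form appears in [L5].

## 2. Conventions and standard facts

We write $\Delta=-\nabla^*\nabla$. Given an oriented orthonormal coframe $e^0,\dots,e^3$, put
$$\Sigma_a=e^0\wedge e^a+e^b\wedge e^c,$$
where $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. We identify $\Lambda^+$ with $\mathbb R^3$, with its dot and cross products, by **declaring the $\Sigma_a$ orthonormal**. Thus $\xi\wedge\xi'=2(\xi\cdot\xi')\,d\mathrm{vol}$.

We regard $W=W_+$ as a trace-free symmetric matrix, with $|W|^2=\sum W_{ab}^2$. Let $\omega$ be the harmonic self-dual form representing $2\pi c_1^+$. For a unitary connection $A$ on the determinant line, write $F_A^+=if$. The harmonic part of $-f$ is $\omega$, so
$$\int|\omega|^2=2\pi^2(c_1^+)^2,\qquad \int\omega\cdot f=-\int|\omega|^2. \tag{3}$$

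Let $\gamma_j$ be Clifford multiplication by $e^j$, with $\gamma_j^2=-1$. On positive spinors set $J_a=\gamma_0\gamma_a=\gamma_b\gamma_c$. These operators are complex-linear and skew-adjoint, and they satisfy the quaternion relations $J_a^2=-1$, $J_aJ_b=J_c$.

On spinors, $\langle\,,\rangle$ denotes the **real** inner product. Define $\sigma=\sigma(\Phi)\in\Lambda^+$ by $\sigma_a=\langle J_a\Phi,i\Phi\rangle$. Then $|\sigma|=|\Phi|^2$. The perturbed Seiberg–Witten equations are
$$D_A\Phi=0,\qquad f=\eta-\sigma(\Phi). \tag{4}$$
Other normalizations of $\sigma$ amount to rescaling $\Phi$.

By (3), a solution with $\Phi\equiv0$ has $\int\eta\cdot\omega=-\int|\omega|^2$. If $\omega\ne0$, the convex set $\{\eta:\int\eta\cdot\omega\ge0\}$ therefore avoids all reducible solutions and lies in the chamber of $\eta=0$. So a non-zero invariant in that chamber implies admissibility. This includes the invariants of [OS] that involve classes in $H_1(M)$. A non-zero Bauer–Furuta invariant also implies admissibility, since translating the monopole map by $\eta$ does not change its stable cohomotopy class (see [IL, §3] for the resulting existence of solutions).

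Let $\mathcal F$ be the curvature of the positive spinor bundle. Its self-dual components are
$$\mathcal F_a:=\mathcal F_{0a}+\mathcal F_{bc}=if_a-\sum_{j=1}^3\Big(W_{aj}+\frac s{12}\delta_{aj}\Big)J_j. \tag{5}$$
The Lichnerowicz formula is $D_A^2=-\Delta+\sum J_a\mathcal F_a$. When $D_A\Phi=0$, it gives
$$\tfrac12\Delta|\Phi|^2=|\nabla\Phi|^2+\tfrac s4|\Phi|^2-f\cdot\sigma. \tag{6}$$

Now assume the hypotheses of Theorem A. A solution of (4) with $\eta=0$ has $\Phi\not\equiv0$, so integrating (6) shows that $s<0$. **In §§3–5 we rescale so that $s=-12$.** By (3), inequality (2) then reads
$$\int|\omega|^2\le\int\Big(4+\tfrac43|W|^2\Big). \tag{7}$$
The Weitzenböck formulas for a harmonic self-dual form and for a divergence-free $W_+$ (see [D], [L5]) become
$$-\Delta\omega=4\omega+2W\omega,\qquad -\Delta W=6W+6W^2-2|W|^2I. \tag{8}$$
Every Einstein metric has constant $s$ and $\delta W_+=0$, by the second Bianchi identity.

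## 3. A Seiberg–Witten inequality for the pair $(\omega,W)$

Define a Hermitian endomorphism of $\Lambda^+\otimes\mathbb C$ by
$$H\zeta=i\,\omega\times\zeta-\tfrac43W\zeta,$$
and let $\lambda$ be its largest eigenvalue. For $\zeta=\alpha+i\beta$ with $\alpha,\beta$ real, set $q(\zeta)=2\,\alpha\times\beta$. Then
$$\mu(\zeta):=\bar\zeta\cdot H\zeta=\omega\cdot q(\zeta)-\tfrac43(\alpha\cdot W\alpha+\beta\cdot W\beta). \tag{9}$$
Given a unit vector $\nu$, take $\sqrt2\alpha,\sqrt2\beta$ to be an orthonormal basis of $\nu^\perp$, in either order. Since $W$ is trace-free, we get
$$\lambda\ge|\omega\cdot\nu|+\tfrac23\,\nu\cdot W\nu. \tag{10}$$

**Lemma 1.** *If $D_A\Phi=0$, then*
$$0\le\int\Big[\lambda|\nabla\Phi|^2+f\cdot\big(|\sigma|\omega-\tfrac23W\sigma\big)+\omega\cdot(I-W)\sigma+\tfrac23|\sigma||W|^2\Big].$$

*Proof.* Put $T_a=i\omega_a-\frac23\sum_jW_{aj}J_j$ and $T=\sum_a\Sigma_a\otimes T_a$. This is a 2-form with values in the skew-adjoint endomorphisms of the positive spinor bundle. It is divergence-free, because $\delta\omega=0$, $\delta W=0$, and Clifford multiplication is parallel.

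Write $\psi_j=\nabla_j\Phi$. Integrating the divergence of the vector field $X_j=\sum_k\langle T_{jk}\Phi,\psi_k\rangle$ gives
$$0=\int\Big[\sum_{j,k}\langle T_{jk}\psi_j,\psi_k\rangle+\sum_a\langle T_a\Phi,\mathcal F_a\Phi\rangle\Big].$$
By (5) and the relation $\langle J_j\Phi,J_k\Phi\rangle=\delta_{jk}|\sigma|$, the second sum equals
$$|\sigma|\,\omega\cdot f+\omega\cdot(I-W)\sigma-\tfrac23f\cdot W\sigma+\tfrac23|\sigma||W|^2 .$$
It remains to bound the first sum by $\lambda|\nabla\Phi|^2$. Work at a point, in a frame that diagonalizes $W$. The first sum is
$$2\sum_{\rm cyc}\big(\langle T_a\psi_0,\psi_a\rangle+\langle T_a\psi_b,\psi_c\rangle\big). \tag{11}$$

Put $v_0=-\psi_0$ and $v_a=J_a\psi_a$. The Dirac equation says that $v_0+v_1+v_2+v_3=0$. Define $\theta_a=\psi_a+J_a\psi_0$, so that
$$J_a\theta_a=v_0+v_a=-(v_b+v_c).$$
It follows that $\sum_a|\theta_a|^2=|\nabla\Phi|^2$, and that
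$$2\langle J_a\psi_0,\psi_a\rangle+2\langle J_a\psi_b,\psi_c\rangle=2\langle v_0,v_a\rangle+2\langle v_b,v_c\rangle=2|\theta_a|^2-|\nabla\Phi|^2 .$$
The Dirac equation also gives $J_c\psi_b-J_b\psi_c-J_a\psi_0=\psi_a$. Hence
$$\langle i\theta_b,\theta_c\rangle=\langle i\psi_b,\psi_c\rangle+\langle i\psi_0,\,J_c\psi_b-J_b\psi_c-J_a\psi_0\rangle=\langle i\psi_b,\psi_c\rangle+\langle i\psi_0,\psi_a\rangle .$$
Since $\operatorname{tr}W=0$, expression (11) equals
$$2\sum_{\rm cyc}\omega_a\langle i\theta_b,\theta_c\rangle-\tfrac43\sum_aW_{aa}|\theta_a|^2 .$$
Write $\theta_a=(\zeta_a',\zeta_a'')$ in a unitary basis of the spinor space. By (9), the last expression is
$$\mu(\zeta')+\mu(\zeta'')\le\lambda(|\zeta'|^2+|\zeta''|^2)=\lambda|\nabla\Phi|^2.\qquad\square$$

We now eliminate the spinor.

**Proposition 2.** *Let $h$ be a smooth function with $h>\lambda$. Define*
$$\xi=(h-\tfrac23W)^{-1}\omega,\qquad \eta=\frac{2\xi}{1+|\xi|},\qquad u=|\eta| .$$
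*Then $|\xi|\le u<1$, and*
$$(h-\tfrac23W)\eta+(u-2)\omega=0. \tag{12}$$
*Moreover,*
$$2\int|\omega|^2\le\int\Big[u\big(3h+\tfrac12\Delta h+\tfrac23|W|^2\big)+\omega\cdot(I-W)\eta\Big]. \tag{13}$$

*Proof.* By (10), $h-\frac23W$ is positive definite. If $\xi=|\xi|\nu$ with $|\nu|=1$, then
$$|\xi|\,(h-\tfrac23\nu\cdot W\nu)=\omega\cdot\nu,$$
so (10) gives $|\xi|<1$. Thus $|\xi|\le u<1$. Equation (12) follows from $2-u=2/(1+|\xi|)$. Also $\omega\cdot\eta>0$ wherever $\omega\ne0$.

For $v\in\Lambda^+$ define
$$V(v)=(h-\tfrac23W)v+(|v|-2)\omega,$$
$$G(v)=|v|\big(3h+\tfrac12\Delta h+\tfrac23|W|^2\big)+\omega\cdot(I-W)v .$$
For any harmonic spinor, (6) gives
$$\int h|\nabla\Phi|^2=\int\Big[|\sigma|\big(3h+\tfrac12\Delta h\big)+h\,f\cdot\sigma\Big].$$
Replace $\lambda$ by $h$ in Lemma 1, insert this identity, and add $2\int|\omega|^2=-2\int\omega\cdot f$. The result is
$$2\int|\omega|^2\le\int\big[f\cdot V(\sigma)+G(\sigma)\big]. \tag{14}$$

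Both $V$ and $G$ are Lipschitz in $v$, uniformly over $M$, and $V(\eta)=0$. Put $c_0=\min(h-\lambda)>0$. For $y=v-\eta$, inequality (10) gives
$$y\cdot V(v)=y\cdot\big(V(v)-V(\eta)\big)\ge h|y|^2-\tfrac23y\cdot Wy-|y|\,|\omega\cdot y|\ge c_0|y|^2 .$$

The form $\eta$ is continuous, so we may choose smooth forms $\eta_N$ with $|\eta_N-\eta|\le1/N$. For large $N$ we have $\int\omega\cdot\eta_N>0$. By admissibility, we can solve (4) with perturbation $N\eta_N$. Dividing the spinor by $\sqrt N$, we obtain a harmonic spinor with $f=N(\eta_N-\sigma)$. With $C$ independent of $N$, we then have
$$\begin{aligned}f\cdot V(\sigma)+G(\sigma)&=-N(\sigma-\eta)\cdot V(\sigma)+N(\eta_N-\eta)\cdot V(\sigma)+G(\sigma)\\&\le-Nc_0|\sigma-\eta|^2+C|\sigma-\eta|+G(\eta)\\&\le G(\eta)+\frac{C^2}{4Nc_0}.\end{aligned}$$
Substituting in (14) and letting $N\to\infty$ proves (13). $\square$

## 4. Two algebraic inequalities

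In this section $\omega\in\mathbb R^3$ is any vector and $W$ is any trace-free symmetric matrix. Let $e\in\mathbb R^3$ and $\zeta=\alpha+i\beta\in\mathbb C^3$ be unit vectors. Write $q=q(\zeta)$ and $\mu=\mu(\zeta)$ as in (9), and note that $|q|\le1$. Define
$$\begin{aligned}
L&=q\cdot(2I+W)\omega+1-|(2W+I)\zeta|^2+\tfrac43|W|^2,\\
F_0&=L-|\omega|^2-4-\tfrac43|W|^2+3(e-q)\cdot\omega,\\
F_1&=3\mu+\omega\cdot(I-W)e-|\omega|^2-4-\tfrac23|W|^2-\tfrac32(e-q)\cdot\big((\mu-\tfrac23W)e-\omega\big).
\end{aligned}$$

**Lemma 3.** $F_0\le0$.

*Proof.* Put $B=2W+I$ and $\rho=|B\zeta|$. Since $B$ is symmetric with trace $3$,
$$B\alpha\times\beta+\alpha\times B\beta=(3I-B)(\alpha\times\beta)=(I-W)q .$$
Hence $|(I-W)q|\le|B\alpha||\beta|+|\alpha||B\beta|\le\rho$. Therefore
$$\begin{aligned}F_0&=-|\omega|^2-\omega\cdot(I-W)q-\rho^2+3e\cdot\omega-3\\&\le-\big(\rho-\tfrac12|\omega|\big)^2-\tfrac34|\omega-2e|^2.\qquad\square\end{aligned}$$

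**Lemma 4.** *$F_1\le0$. Equality forces $W=0$ and $\omega=2e$.*

*Proof.* Let $S=\alpha\alpha^T+\beta\beta^T$, so that $\operatorname{tr}S=1$ and $\mu=\omega\cdot q-\frac43\langle W,S\rangle$. Decompose
$$\omega=re+\omega',\qquad We=xe+m,\qquad q=ze+p,\qquad Se=te+n,$$
with $\omega',m,p,n\perp e$. Let $W^\circ$ and $S^\circ$ be the trace-free parts of the $2\times2$ blocks of $W$ and $S$ on $e^\perp$. Then
$$|W|^2=\tfrac32x^2+2|m|^2+|W^\circ|^2,\qquad \langle W,S\rangle=\tfrac12x(3t-1)+2m\cdot n+\langle W^\circ,S^\circ\rangle .$$

*Step 1: relations between $q$ and $S$.* We have $|p|^2\le1-z^2$, and
$$2|S^\circ|^2=(1-t)^2-z^2,\qquad n\cdot p=-tz,\qquad 4|n|^2+|p|^2=4t(1-t). \tag{15}$$
The first identity holds because the block of $S$ on $e^\perp$ has trace $1-t$ and determinant $z^2/4$. The second follows from $Sq=0$.

For the third, multiply $\zeta$ by a unit complex number so that $\beta\perp e$. This changes neither $q$ nor $S$. Writing $\alpha=\alpha_1e+\alpha'$ with $\alpha'\perp e$, we get $t=\alpha_1^2$, $n=\alpha_1\alpha'$ and $p=2\alpha_1\,e\times\beta$. The identity follows.

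*Step 2: completing squares.* Put
$$d=1-z,\qquad \kappa=\tfrac32(1+z),\qquad \hat r=r+\tfrac12x-2,\qquad \hat\omega=\omega'+\tfrac12m,$$
$$Q=\hat r^2+\tfrac34x^2+|\hat\omega|^2+\tfrac{13}{12}|m|^2+\tfrac23|W^\circ|^2 .$$
We have $(\mu-\frac23W)e-\omega=De-(\frac23m+\omega')$, where
$$D=\mu-\tfrac23x-r=-dr-2tx+\omega'\cdot p-\tfrac83m\cdot n-\tfrac43\langle W^\circ,S^\circ\rangle .$$
Substitution gives $F_1=\kappa D-p\cdot(m+\frac32\omega')-Q$. With $y=4(1+z)n+(1+\frac34z)p$, this reads
$$F_1=-2\kappa d-\kappa d\,\hat r+\kappa\big(\tfrac d2-2t\big)x+\tfrac32z\,p\cdot\hat\omega-y\cdot m-\tfrac43\kappa\langle W^\circ,S^\circ\rangle-Q. \tag{16}$$
Complete the squares in $\hat r,x,\hat\omega,m,W^\circ$, using $\frac{13}{12}\ge1$:
$$F_1\le-2\kappa d+\kappa^2\Big[\tfrac14d^2+\tfrac13\big(\tfrac d2-2t\big)^2+\tfrac23|S^\circ|^2\Big]+\tfrac9{16}z^2|p|^2+\tfrac14|y|^2 .$$

*Step 3: simplification.* By (15), the square bracket equals $\frac13\big(2d-2(2-z)t+5t^2\big)$, and
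$$\tfrac14|y|^2=(1+z)^2(4t-4t^2-|p|^2)-(1+z)\big(2z+\tfrac32z^2\big)t+\tfrac14\big(1+\tfrac34z\big)^2|p|^2 .$$
Collecting terms gives
$$\begin{aligned}F_1\le{}&-\tfrac32(1+z)d^2+\tfrac12(1+z)(2+z)\big(t-\tfrac34|p|^2\big)\\&-\tfrac14(1+z)^2t^2+\big(\tfrac5{64}z^2-\tfrac12z\big)|p|^2 .\end{aligned}$$
Again by (15),
$$t-\tfrac34|p|^2=d^2-(d-t)^2-|n+p|^2\le d^2 .$$
Hence
$$F_1\le-\tfrac12d^2(1-z^2)+\big(\tfrac5{64}z^2-\tfrac12z\big)|p|^2. \tag{17}$$

Suppose $|z|<1$. The right side of (17) is affine in $|p|^2\in[0,1-z^2]$. It is negative at the left endpoint. At the right endpoint it equals $-(1-z^2)\big(\frac12d+\frac{27}{64}z^2\big)<0$. Thus $F_1<0$.

If $z=-1$, then $\kappa=0$ and $p=0$. If $z=1$, then $d=0$ and $p=0$, and (15) gives $t=0$, $n=0$, $S^\circ=0$. In both cases (16) reduces to $F_1=-Q$. Finally, $Q\ge0$ vanishes only when $W=0$ and $\omega=2e$. $\square$

## 5. Proof of Theorem A

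For $0<\varepsilon\le1$ set
$$h=\varepsilon\log\operatorname{tr}\exp(H/\varepsilon).$$
This function is smooth, and $\lambda<h\le\lambda+\varepsilon\log3$.

At a given point, let $\zeta_1,\zeta_2,\zeta_3$ be a unitary eigenbasis of $H$, with eigenvalues $\mu_j=\mu(\zeta_j)$. Put $w_j=\exp\big((\mu_j-h)/\varepsilon\big)$. Then
$$\sum_jw_j=1,\qquad \sum_jw_j(h-\mu_j)=-\varepsilon\sum_jw_j\log w_j\le\varepsilon\log3. \tag{18}$$

The function $P\mapsto\varepsilon\log\operatorname{tr}\exp(P/\varepsilon)$ on Hermitian matrices is convex and unitarily invariant. Its differential at $H$ is $P\mapsto\sum w_j\,\bar\zeta_j\cdot P\zeta_j$. The chain rule in a synchronous frame therefore gives
$$\Delta h\ge\sum_jw_j\,\bar\zeta_j\cdot(\Delta H)\zeta_j .$$
Now $H$ depends linearly on $(\omega,W)$, through a parallel bundle map. So (8) shows that, for unit $\zeta$,
$$-\tfrac12\,\bar\zeta\cdot(\Delta H)\zeta=q\cdot(2I+W)\omega-4\,\bar\zeta\cdot W\zeta-4|W\zeta|^2+\tfrac43|W|^2=L(\zeta).$$
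Thus
$$-\tfrac12\Delta h\le\sum_jw_jL(\zeta_j). \tag{19}$$

Apply Proposition 2 with this $h$. We have $\int u\,\Delta h=-\int(1-u)\Delta h$ and $1-u>0$. Hence (13) and (19) imply
$$\int\Big(|\omega|^2-4-\tfrac43|W|^2\Big)\le\int\sum_jw_jK(\zeta_j), \tag{20}$$
where
$$K(\zeta)=u\big(3h+\tfrac23|W|^2\big)+\omega\cdot(I-W)\eta+(1-u)L(\zeta)-|\omega|^2-4-\tfrac43|W|^2 .$$
The sum $\sum_j w_jK(\zeta_j)$ is continuous on $M$ and independent of the choice of eigenbasis.

At each point write $\eta=ue$ with $|e|=1$, choosing $e$ arbitrarily if $u=0$. By (12),
$$u\big((\mu-\tfrac23W)e-\omega\big)-2(1-u)\omega=u(\mu-h)e .$$
Comparing the definitions of $K$, $F_0$ and $F_1$, we obtain the identity
$$K=uF_1+(1-u)F_0+\tfrac32(1+e\cdot q)\,u\,(h-\mu). \tag{21}$$

At each point of $M$ let $\Gamma=-\max F_1$, the maximum being over all unit $e$ and $\zeta$. This is a continuous function on $M$, independent of $\varepsilon$. By Lemma 4 we have $\Gamma\ge0$, and $\Gamma$ can vanish only where $W=0$ and $|\omega|=2$.

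Since $h$ is bounded uniformly in $\varepsilon$, there is a constant $C_0$, independent of $\varepsilon$, with $u\ge|\xi|\ge|\omega|/C_0$. Lemma 3, (18) and (21) now give
$$\sum_jw_jK(\zeta_j)\le-C_0^{-1}|\omega|\,\Gamma+3\varepsilon\log3 .$$
Letting $\varepsilon\to0$ in (20), we conclude that
$$\int|\omega|^2+C_0^{-1}\int|\omega|\,\Gamma\le\int\Big(4+\tfrac43|W|^2\Big).$$
This proves (7), and hence (2).

Suppose equality holds in (2). Then at each point either $\omega=0$, or else $|\omega|=2$ and $W=0$. Since $M$ is connected and $\omega\not\equiv0$, we have $|\omega|\equiv2$ and $W\equiv0$. So $g$ is almost-Kähler, with symplectic form $\omega/2$. By (8),
$$0=\tfrac12\Delta|\omega|^2=|\nabla\omega|^2-4|\omega|^2,$$
so $\nabla\omega$ vanishes nowhere.

For an almost-Kähler structure, $\nabla\omega$ and the Nijenhuis tensor have the same zeros. Armstrong [A] proved that a closed almost-complex 4-manifold with nowhere-zero Nijenhuis tensor satisfies $5\chi+6\tau=0$. (Both facts are recalled in [K, §2].) This gives the stated conditions for equality.

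An Einstein metric with $s\ne0$ has $\chi>0$ and $2\chi+3\tau>0$. Hence $5\chi+6\tau=\chi+2(2\chi+3\tau)>0$, and equality is impossible. $\square$

## 6. Obstructions to Einstein metrics

**Proof of Theorem B.** Let $M$ be the connected sum, and put $c=(2\chi+3\tau)(X)$. Suppose that $g$ is an Einstein metric on $M$. We choose a spin$^c$ structure as in [L3, §3].

Let $a$ be the pull-back to $M$ of the first Chern class of a spin$^c$ structure on $X$ with non-zero invariant. Its moduli space has non-negative dimension, so $a^2\ge c>0$. Choose the signs of the exceptional classes $E_j$ so that $a^+\cdot E_j\ge0$, and take the spin$^c$ structure on $M$ with $c_1=a+\sum E_j$. Then
$$c_1^+\cdot a^+\ge(a^+)^2\ge a^2\ge c .$$
By Cauchy–Schwarz, $(c_1^+)^2\ge c$. When $b_+=1$, the same inequality shows that $c_1^+$ and $a^+$ have the same time orientation. Thus the chamber of $g$ corresponds to the small-perturbation chamber on $X$.

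By the blow-up formula [FS] and the formula for adding copies of $S^1\times S^3$ [OS], this spin$^c$ structure has non-zero invariant. It is therefore admissible, and Theorem A gives
$$c-k-4\ell=(2\chi+3\tau)(M)>\tfrac34c .$$
Hence $k+4\ell<c/4$. $\square$

For instance, a smooth sextic in $\mathbb{CP}_3$ has $c_1^2=24$. Six blow-ups now exclude Einstein metrics, where [L3] needed eight. If $X$ is minimal of general type with $c_1^2(X)=4$, a single blow-up suffices.

**An infinite family.** For $a,b\ge3$, let $Y(a,b)$ be a double cover of $\mathbb{CP}_1\times\mathbb{CP}_1$ branched along a smooth curve of bidegree $(2a,2b)$. It is simply connected with ample canonical bundle, and it has $c_1^2=4(a-2)(b-2)$ and $p_g=(a-1)(b-1)$. For $n\ge5$ put
$$M_n=Y(5,n+1)\,\#\,(4n-8)\overline{\mathbb{CP}}_2,\qquad N_n=Y(3,2n+1).$$
Both have $p_g=4n$ and $c_1^2=8n-4$. Their signature $-24n-12$ is not divisible by $8$, so both intersection forms are odd. By Freedman's theorem they are homeomorphic.

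The surface $N_n$ is Kähler–Einstein by the Aubin–Yau theorem. On the other hand, $c_1^2(Y(5,n+1))=12(n-1)$, and
$$\tfrac14\cdot12(n-1)\le4n-8<\tfrac13\cdot12(n-1).$$
So no $M_n$ admits an Einstein metric, although each lies below the old threshold.

The next result improves the range $\frac8{23}\le|r|<1$ obtained in [L3, §3].

**Corollary 5.** *For every rational $r$ with $\frac7{27}\le|r|<1$, there is a simply connected 4-manifold with $\tau/\chi=r$ and no Einstein metric.*

*Proof.* We follow [L3]. For every sufficiently large even $m$, Chen [C] constructed a simply connected minimal surface of general type with $\tau=m$ and $\chi=4m$, so $c_1^2=11m$. By Theorem B, its blow-up at $k\ge11m/4$ points has no Einstein metric. The ratios $(m-k)/(4m+k)$ obtained in this way exhaust $\mathbb Q\cap(-1,-\frac7{27}]$. Reversing the orientation gives the positive values. $\square$

**Corollary 6.** *Let $X_1,\dots,X_4$ be almost-complex 4-manifolds with non-zero mod 2 Seiberg–Witten invariant. Assume that $b_1(X_j)=0$, $b_+(X_j)\equiv3\pmod4$ and $\sum_{j=1}^4b_+(X_j)\equiv4\pmod8$. Let $N$ have $b_+(N)=0$, and let $m\in\{2,3,4\}$. Then $M=X_1\#\cdots\#X_m\#N$ has no Einstein metric if*
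$$4(m-1)+4b_1(N)+b_-(N)\ge\tfrac14\sum_{j=1}^mc_1^2(X_j).$$

Ishida and LeBrun proved this with $\frac13$ in place of $\frac14$.

*Proof.* Put $c=\sum_{j\le m} c_1^2(X_j)$. Then
$$(2\chi+3\tau)(M)=c-4(m-1)-4b_1(N)-b_-(N).$$
If $c\le0$, this is negative and the Hitchin–Thorpe inequality applies. Suppose $c>0$. It is shown in [IL] that for every metric on $M$ there is a spin$^c$ structure with non-zero Bauer–Furuta invariant and $(c_1^+)^2\ge c$. Now apply Theorem A. $\square$

## 7. Proof of Theorem C

We use a result of Kim [K, §3]. For $n\ge11$, the manifold $M=\mathbb{CP}_2\#n\overline{\mathbb{CP}}_2$ carries a scalar-flat Kähler metric with arbitrarily small deformations that are almost-Kähler and satisfy $W_+=0$, but are not Kähler.

Choose a sequence $g_j$ of such deformations converging to the Kähler metric, all of unit volume. Let $\Omega_j$ be their symplectic forms. The Weitzenböck formula for $\Omega_j$ shows that $s_j\le0$ and $s_j\not\equiv0$. Moreover, $s_j\to0$ uniformly. Put $a_j=-\int s_j>0$.

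Blair's formula (see [L3, §2]) states that an almost-Kähler 4-manifold satisfies $4\pi c_1\cdot[\Omega]=\int\frac12(s+s^*)$. When $W_+=0$, the $*$-scalar curvature is $s^*=s/3$. Since $b_+=1$ and $[\Omega_j]^2=2$, we obtain
$$4\pi c_1\cdot[\Omega_j]=-\tfrac23a_j,\qquad (c_1^+)^2=\frac{a_j^2}{72\pi^2}.$$
As $c_1\cdot[\Omega_j]<0$, the chamber of $g_j$ is the one in which Taubes [T] shows that the canonical spin$^c$ structure has invariant $\pm1$. This structure is therefore admissible for every metric conformal to $g_j$.

Let $Y_j$ be the Yamabe constant of $g_j$. Testing with a constant function gives $Y_j\le-a_j$.

For a lower bound, fix $\theta>0$. Write a test function as $\varphi=c+\psi$, with $c$ constant and $\int\psi=0$. Then $\varphi^2\le(1+\theta)c^2+(1+\theta^{-1})\psi^2$. The metrics $g_j$ satisfy a uniform Poincaré inequality, and $\|s_j\|_\infty\to0$. So for all large $j$, independently of $\varphi$,
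$$\int\big(6|d\varphi|^2+s_j\varphi^2\big)\ge-(1+\theta)a_jc^2\ge-(1+\theta)a_j\|\varphi\|_{L^4}^2 .$$
It follows that $Y_j/a_j\to-1$.

Let $\hat g_j$ be the unit-volume Yamabe metric conformal to $g_j$. It has constant scalar curvature $Y_j$ and $W_+=0$, so it satisfies the hypotheses of (2). Since $c_1^+$ is conformally invariant,
$$\frac{\mathcal E(\hat g_j)}{(c_1^+)^2}=\frac{Y_j^2/96\pi^2}{a_j^2/72\pi^2}\longrightarrow\frac34.\qquad\square$$

## References

[A] J. Armstrong, *On four-dimensional almost Kähler manifolds*, Quart. J. Math. Oxford 48 (1997), 405–415.

[C] Z. Chen, *On the geography of surfaces. Simply connected minimal surfaces with positive index*, Math. Ann. 277 (1987), 141–164.

[D] A. Derdziński, *Self-dual Kähler manifolds and Einstein manifolds of dimension four*, Compositio Math. 49 (1983), 405–433.

[FM] M. Furuta and S. Matsuo, *The perturbation of the Seiberg–Witten equations revisited*, arXiv:1405.1219.

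[FS] R. Fintushel and R. Stern, *Immersed spheres in 4-manifolds and the immersed Thom conjecture*, Turkish J. Math. 19 (1995), 145–157.

[IL] M. Ishida and C. LeBrun, *Curvature, connected sums, and Seiberg–Witten theory*, Comm. Anal. Geom. 11 (2003), 809–836; arXiv:math/0111228.

[K] I. Kim, *Almost-Kähler anti-self-dual metrics*, Ann. Global Anal. Geom. 49 (2016); arXiv:1511.07656.

[L1] C. LeBrun, *Four-manifolds without Einstein metrics*, Math. Res. Lett. 3 (1996), 133–147.

[L2] C. LeBrun, *Weyl curvature, Einstein metrics, and Seiberg–Witten theory*, Math. Res. Lett. 5 (1998), 423–438.

[L3] C. LeBrun, *Ricci curvature, minimal volumes, and Seiberg–Witten theory*, Invent. Math. 145 (2001), 279–316; arXiv:math/0003068.

[L4] C. LeBrun, *Yamabe constants and the perturbed Seiberg–Witten equations*, Comm. Anal. Geom. 5 (1997), 535–553.

[L5] C. LeBrun, *Einstein metrics, harmonic forms, and symplectic four-manifolds*, arXiv:1408.1078.

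[L6] C. LeBrun, *An overview of Einstein 4-manifolds*, arXiv:2609.03033.

[OS] P. Ozsváth and Z. Szabó, *Higher type adjunction inequalities in Seiberg–Witten theory*, J. Differential Geom. 55 (2000), 385–440.

[T] C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994), 809–822.
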